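\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\Dl}{D^{\mathrm{lox}}}
\newcommand{\Bir}{\mathsf{Bir}(\PP^2)}
\newcommand{\Isom}{\mathsf{Isom}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\PSL}{\mathsf{PSL}}
\newcommand{\SU}{\mathsf{SU}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Quasi-projective groups and the Cremona group]{Quasi-projective groups, complex hyperbolic lattices and the Cremona group}
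\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct pluriharmonic maps, in general of infinite energy, from quasi-projective manifolds to real hyperbolic spaces of any dimension, and use them to study representations in the plane Cremona group. In particular, every embedding of a lattice of $\SU(m,1)$, $m\geq 2$, has bounded degree. If the lattice is not uniform, then $m=2$ and the embedding is conjugate to a linear one.
\end{abstract}

\begin{center}
{\sc Table of Contents}
\end{center}
\begin{itemize}
\item[] \S\ref{intro} Introduction \hfill p.~\pageref{intro}
\item[] \S\ref{prelim} Preliminaries \hfill p.~\pageref{prelim}
\item[] \S\ref{sec:exist} Existence of pluriharmonic maps \hfill p.~\pageref{sec:exist}
\item[] \S\ref{sec:leaves} Factorization of pluriharmonic maps \hfill p.~\pageref{sec:leaves}
\item[] \S\ref{sec:cremona} Representations in the Cremona group \hfill p.~\pageref{sec:cremona}
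\item[] \S\ref{sec:lattices} Rigidity of complex hyperbolic lattices \hfill p.~\pageref{sec:lattices}
\end{itemize}

\section{Introduction}\label{intro}

This paper concerns homomorphisms from fundamental groups of algebraic varieties to the group $\Bir$ of birational transformations of the complex projective plane. Cantat \cite{Ca} proved that an infinite subgroup of $\Bir$ with property (T) is conjugate to a subgroup of $\PGL_3(\C)$, and raised the corresponding question for lattices of $\SU(m,1)$. Delzant and Py \cite{DP} gave a partial answer: an embedded uniform lattice either has bounded degree or fixes a unique point at infinity of the Picard--Manin space. They left open the second possibility, as well as the case of non-uniform lattices and of quasi-projective groups. Irreducible lattices of rank at least two were recently treated by Zhao \cite{Z2}. Here we address the cases left open in \cite{DP}.

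The following notation is fixed:
\begin{itemize}
\item $X$ is a smooth connected complex quasi-projective variety of dimension $n$;
\item $\bar X$ is a smooth projective compactification, and $D=\bar X\setminus X=\bigcup D_i$ is a simple normal crossing divisor;
\item $\gamma_i\in\pi_1(X)$ is a meridian around $D_i$;
\item $\HH$ is a real hyperbolic space of finite or infinite dimension;
\item a \emph{fibration} $f:X\to C$ is a dominant morphism to a smooth curve with irreducible general fiber;
\item $F_f$ is the image in $\pi_1(X)$ of the fundamental group of a general fiber of $f$. It is a normal subgroup.
\end{itemize}
A group acting on $\HH$ is \emph{non-elementary} if it has no finite orbit in $\HH\cup\partial\HH$, and \emph{minimal} if it preserves no proper closed totally geodesic subspace. A subgroup of $\Bir$ is \emph{bounded} if its elements have bounded degree, and \emph{non-elementary} if its action on the Picard--Manin hyperbolic space is.

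Our results are the following three theorems.

\begin{theorem}[Lattices]\label{lattices}
Let $\Gamma$ be a lattice in $\SU(m,1)$, $m\geq2$, and let $\rho:\Gamma\to\Bir$ be a homomorphism with finite kernel. Then $\rho(\Gamma)$ is bounded. Furthermore:
\begin{itemize}
\item[(i)] If $\Gamma$ is not uniform, then $m=2$ and $\rho(\Gamma)$ is conjugate to a subgroup of $\PGL_3(\C)$.
\item[(ii)] If $\Gamma$ is uniform, then $\rho(\Gamma)$ is conjugate to a subgroup of $\PGL_3(\C)$, or a finite index subgroup of $\Gamma$ embeds in $\PGL_2(\C)$.
\end{itemize}
\end{theorem}

The standard representations of lattices of $\SU(2,1)$ show that (i) is sharp. For uniform lattices, what remains is a question about linear groups, namely which of them virtually embed in $\PGL_2(\C)$ or $\PGL_3(\C)$. We do not answer that question.

\begin{theorem}[Cremona representations]\label{cremona}
Let $\rho:\pi_1(X)\to\Bir$ be a homomorphism with unbounded image $G$. Assume one of the following:
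\begin{itemize}
\item[(A)] $G$ is non-elementary and is not conjugate to a subgroup of $(\C^*)^2\rtimes\mathsf{GL}_2(\Z)$.
\item[(B)] $G$ has no infinite virtually solvable normal subgroup, and each $\rho(\gamma_i)$ generates a bounded group.
\end{itemize}
Then there is a fibration $f:X\to C$ such that $\rho(F_f)$ is finite.
\end{theorem}

For compact $X$, case (A) is proved in \cite{DP}. Case (B) covers subgroups of the Jonqui\`eres group and is new even when $X$ is projective. Its hypotheses play the role of Zariski density and quasi-unipotence at infinity in the theorem of Corlette and Simpson \cite{CS} on rank two representations.

\begin{theorem}[Factorization]\label{hyperbolic}
Let $\rho:\pi_1(X)\to\Isom(\HH)$ be non-elementary and minimal. Then one of the following holds:
\begin{itemize}
\item[(i)] There is a fibration $f:X\to C$ such that $\rho(F_f)$ is trivial.
\item[(ii)] $\rho=\Psi\circ\vartheta$, where $\mathsf G$ is $\PSL_2(\R)$ or $\PGL_2(\R)$, $\vartheta:\pi_1(X)\to\mathsf G$ has dense image, and $\Psi:\mathsf G\to\Isom(\HH)$ is a continuous homomorphism.
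\end{itemize}
\end{theorem}

No condition is imposed on the monodromy at infinity. For compact K\"ahler manifolds this is the main theorem of \cite{DP}, where it is also shown that (ii) occurs in infinite dimension. For representations in $\mathsf{SL}_2(\C)$, see \cite{CS}, \cite{LPT}. Pluriharmonic maps of infinite energy were constructed for finite dimensional targets in \cite{JZ}, \cite{Mo}, \cite{DM2}. Our target is not locally compact, and we give a separate construction.\\

{\it Summary of the paper}. Suppose that a meridian translates along a geodesic of $\HH$. Then every equivariant map has infinite energy. We solve Dirichlet problems on an exhaustion of $X$ with the boundary values of a prototype map, and control the solutions by an energy from which the divergent part has been subtracted. Prototype maps go back to Lohkamp \cite{Lo}. For punctured Riemann surfaces and CAT(0) targets, this exhaustion argument and the convexity of a modified energy are due to Daskalopoulos and Mese \cite{DM1}. We make the subtraction with a co-closed one-form. The modified energy density is then nonnegative, and it controls the error terms in Sampson's Bochner formula. Strict convexity takes the place of local compactness.

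The limit map is constant along the leaves of a holomorphic foliation. Either almost every leaf has finite volume, and is therefore algebraic, or the holonomy produces an action of $\PSL_2(\R)$. The idea of extending $\rho$ to such an action is from \cite{DP}.

The Jonqui\`eres group acts on a family of trees and permutes them \cite{LPU}. The stabilizer of one tree may have infinite index, so we work throughout on coverings of $X$, as in \cite{DG}. When the action on the base of the pencil has finite kernel, the edge stabilizers are virtually solvable. This fact is also used in \cite{Z2}; we combine it with the algebraic torus theorem.

\section{Preliminaries}\label{prelim}

Theorems \ref{cremona} and \ref{hyperbolic} are trivial for curves, so we assume $n\geq2$.

\subsection{Hyperbolic spaces}\label{sub:hyp}
We refer to \cite{BIM}, \cite{DSU} for this material. The space $\HH$ is one sheet of the hyperboloid $\langle x,x\rangle=-1$ in a Hilbert space $V$ with a Lorentz form, and $\cosh\dist(x,y)=-\langle x,y\rangle$. Its boundary is a sphere, which we give a round metric. A distance preserving bijection between subsets that span dense subspaces of $V$ extends uniquely to an isometry.

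A non-elementary group preserves a unique minimal closed totally geodesic subspace. This subspace contains the axes of its loxodromic elements and is separable if the group is countable. The group contains a nonabelian free group and two loxodromic elements $g_1,g_2$ without a common fixed point. For such a pair,
\begin{gather}
\{x\in\HH:\dist(x,g_kx)\leq c,\ k=1,2\}\ \text{ is bounded for every } c, \label{proper}\\
\inf_{\xi\in\partial\HH}\ \max_{k=1,2}\ \dist(\xi,g_k\xi)>0. \label{nofix}
\end{gather}

\begin{lemma}\label{normal}
A nontrivial normal subgroup $N$ of a non-elementary minimal group $G\subset\Isom(\HH)$ is non-elementary.
\end{lemma}

\begin{proof}
If $N$ has a bounded orbit, its fixed set is a nonempty proper $G$-invariant subspace, which is impossible. If $N$ has a finite orbit in $\partial\HH$, the union of all such orbits is $G$-invariant and hence infinite. A finite index subgroup of $N$ then fixes three points of $\partial\HH$, and so a point of $\HH$. Thus $N$ again has a bounded orbit.
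\end{proof}

The \emph{mean} of points $x_i$ with weights $\chi_i\geq0$, $\sum\chi_i=1$, is the point $\bar x\in\HH$ on the ray through $\sum\chi_ix_i$. If the points and weights vary smoothly and $\max\dist(x_i,x_j)\leq R$, then
\begin{equation}\label{mean}
|d\bar x|\leq C_R\Big(\sum|dx_i|+\max\dist(x_i,x_j)\sum|d\chi_i|\Big).
\end{equation}

By \cite[Theorem A]{BIM}, the vertices of a simplicial tree $\TT$ embed as a spanning subset of a hyperbolic space $\HH_\TT$, with $\cosh\dist=e^{d_\TT}$. Isomorphisms of trees extend to isometries. Since $|\dist-d_\TT|\leq\log2$, the ends of $\TT$ embed in $\partial\HH_\TT$ and translation lengths are preserved. In particular, they are integers. We call an action on $\TT$ non-elementary if it has no finite orbit of vertices or ends. The action on $\HH_\TT$ is then non-elementary, and an element acting trivially on its minimal subspace fixes infinitely many ends of $\TT$, and hence an edge.

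\subsection{Harmonic sections}\label{sub:sections}
We write $d^c=Jd=i(\bar\partial-\partial)$, so that $d^c\log|z|=d\arg z$. Let $s_i$ be a section defining $D_i$, of small norm, and let $\omega_0$ be a sufficiently large K\"ahler form on $\bar X$. Put
\[
\sigma=\sum\log(-\log|s_i|^2),\qquad\omega=\omega_0-dd^c\sigma.
\]
Then $\omega$ is a complete K\"ahler metric of finite volume on $X$, and $\omega\geq c\,\omega_0$. Near $D$ it is equivalent to a product of Poincar\'e metrics on punctured disks and Euclidean metrics on disks. The forms $d\sigma$ and $dd^c\sigma$ are bounded \cite{CG}. Coverings of $X$ carry the pullback of $\omega$.

Given $\rho:\pi_1(M)\to\Isom(\HH)$, we identify equivariant maps $\tilde M\to\HH$ with sections of the flat $\HH$-bundle over $M$. On a smooth relatively compact domain with nonempty boundary, the Dirichlet problem has an energy minimizing solution. Its interior Lipschitz constant is bounded in terms of its local energy \cite[Theorems 2.2, 2.4.6, 2.7.2]{KS1}. It is smooth in the interior \cite{DP} and satisfies
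\begin{equation}\label{harm}
\triangle u=|du|^2u
\end{equation}
as a $V$-valued function. By the elliptic estimates, which hold for functions with values in a Hilbert space, local bounds for $u$ and $du$ give local bounds for all derivatives.

\subsection{Fibrations}
We denote the normalization of $Y$ by $Y^\nu$.

\begin{lemma}\label{shaf}
Let $\rho:\pi_1(X)\to G$ be a surjection onto an infinite group. Assume that $\pi_1(Y^\nu)$ has finite image in $G$ for uncountably many irreducible closed hypersurfaces $Y\subset X$. Then there is a fibration $f:X\to C$ with $\rho(F_f)$ finite.
\end{lemma}

\begin{proof}
We use the Shafarevich map \cite[Theorem 4.1]{Ko}. It is a dominant rational map $f$ on $X$ with irreducible general fiber and the following property. There are countably many proper subvarieties of $X$ such that an irreducible closed subvariety $Y$ lying in none of them is contracted to a point if and only if $\pi_1(Y^\nu)$ has finite image in $G$.

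Here $f$ contracts infinitely many hypersurfaces, so its target has dimension at most one. Since $G$ is infinite, the target is a curve $C$, which we take smooth and projective. Resolve $f$ by a modification $X'\to X$; this does not change $\pi_1$. Then $\rho(F_f)$ is finite. For a small Zariski open set $C_0\subset C$, the group $\pi_1(C_0)$ surjects onto $G/\rho(F_f)$. If $f$ were undefined at a point $x\in X$, the fiber of $X'$ over $x$ would contain a curve dominating $C$. Its monodromy is trivial, so a finite index subgroup of $\pi_1(C_0)$ would map trivially to $G/\rho(F_f)$, and $G$ would be finite. Thus $f$ is a morphism.
\end{proof}

\section{Existence of pluriharmonic maps}\label{sec:exist}

In this section and the next, $\pi:M\to X$ is a connected covering and $\rho:\pi_1(M)\to\Isom(\HH)$ is non-elementary and minimal. We assume one of the following:
\begin{itemize}
\item[(I)] $M=X$.
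\item[(II)] There is a smooth section $v$ over $M$ with $\int_M|dv|^2<\infty$.
\end{itemize}

In case (I), we call $D_i$ elliptic, parabolic or loxodromic according to the type of $\rho(\gamma_i)$, and let $\Dl$ be the union of the loxodromic components. An isometry commuting with a loxodromic one preserves its oriented axis. Hence, if $U\subset\bar X$ is a small neighborhood of $\Dl$, the axes of the loxodromic meridians form a flat bundle of geodesics over $U\setminus D$. Its orientation bundle $\mathcal O$, a flat real line bundle, extends to $U$.

For a section $u$ over $U\setminus D$, let $r_u$ be the distance from $u$ to the axis, and let $t_u$ be the arclength coordinate of the projection of $u$ to the axis. The function $t_u$ is multivalued, but $dt_u$ is a closed $\mathcal O$-valued form and $t_u-t_{u'}$ is a section of $\mathcal O$. In Fermi coordinates one has
\begin{equation}\label{fermi}
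|du|^2-|dt_u|^2\geq\tanh^2(r_u)\,|du|^2.
\end{equation}
In case (II), we set $U=\Dl=\emptyset$.

For a smooth section $u$, let $T=\langle du\wedge d^cu\rangle$. This is a nonnegative $(1,1)$-form on $M$ with trace $|du|^2$. We now state the existence theorem.

\begin{theorem}[Pluriharmonic sections]\label{exist}
If $U$ is small enough, there is a section $u$ over $M$ with the following properties:
\begin{itemize}
\item[(i)] $u$ has finite energy outside every neighborhood of $\Dl$, and on $\{r_u\geq\delta\}$ for every $\delta>0$.
\item[(ii)] $dd^cu=Tu$ and $T\wedge T=0$.
\item[(iii)] $u$ is real analytic, and $Z=\{du=0\}$ is a proper complex analytic subset of $M$.
\end{itemize}
\end{theorem}

\begin{proof}
The three properties are Lemmas \ref{limit}, \ref{bochner} and \ref{analytic} below.
\end{proof}

We begin with the boundary values.

\begin{lemma}[The prototype section]\label{proto}
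In case (I), after shrinking $U$, there are a smooth section $v$ over $X$ and a smooth section $\varphi$ of $\mathcal O$ over $U\setminus\Dl$, vanishing outside a compact subset of $U$, such that:
\begin{itemize}
\item $|dv|$ is bounded outside every neighborhood of $\Dl$;
\item $v$ lies on the axis over $U\setminus D$;
\item $dt_v-d^c\varphi$ extends smoothly to $U$.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $\bar X$ by finitely many small coordinate polydisks $P$ in which $D=\{z_1\cdots z_k=0\}$. Write $z_i=e^{-y_i+\sqrt{-1}\,\theta_i}$ with $y_i\geq1$. The monodromies $g_1,\dots,g_k$ commute. We define a section $v_P$ over $P\setminus D$ as follows:
\begin{itemize}
\item If all $g_i$ are elliptic, $v_P$ is a common fixed point.
\item If some $g_i$ is loxodromic, every $g_i$ translates its axis by some $\ell_i\in\R$, and $\ell_i=0$ exactly when $g_i$ is elliptic. Let $v_P$ be the point of the axis with coordinate $\sum\ell_i\theta_i/2\pi$.
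\item Otherwise, let $I\neq\emptyset$ index the parabolic $g_i$. All $g_i$ fix the same point at infinity and preserve its horospheres. In the upper half-space model they are affine isometries of the horizontal Hilbert space. The elliptic ones have a nonempty common fixed affine subspace, which the others preserve. Choose a smooth equivariant map $b$ from $\R^I$ to this subspace, and let
\[
v_P=\Big(b\big((\theta_i)_{i\in I}\big),\ \prod_{i\in I}y_i\Big).
\]
Since $|d\theta_i|+|dy_i|\leq Cy_i$, the derivative of $v_P$ is bounded.
\end{itemize}
Let $v$ be the mean of the $v_P$, weighted by a smooth partition of unity on $\bar X$. We examine $v$ near a point $p\in\bar X$. Only polydisks containing $p$ contribute.

If all components of $D$ through $p$ are elliptic, each $v_P$ extends smoothly across $p$. If $p$ is on a parabolic component, all $v_P$ are of the third kind, with the same point at infinity. Near $p$ their heights have bounded ratios and their horizontal parts have bounded differences. In both situations the $v_P$ have bounded derivatives and bounded mutual distances, so $|dv|$ is bounded near $p$ by \eqref{mean}.

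If $p\in\Dl$, all $v_P$ lie on the same axis, and near $p$
\[
t_{v_P}=\sum_{z_i(p)=0}\frac{\ell_i}{2\pi}\theta_i+\text{a smooth function}.
\]
The mean commutes with translations of the axis, so $t_v$ has the same form. Shrink $U$ so that it is covered by such neighborhoods. Using a partition of unity, choose $\varphi$ with compact support in $U$ such that $\varphi-\sum\frac{\ell_i}{2\pi}\log|z_i|$ is locally smooth. Then $dt_v-d^c\varphi$ is smooth.
\end{proof}

In case (II), we use the given section $v$ and put $\varphi=0$.

\begin{definition}
The \emph{modified energy} of a section $u$ is $\E(u)=\int_Me(u)$, where $e(u)=|du|^2$ outside $U$ and
\[
e(u)=\big(|du|^2-|dt_u|^2\big)+|dt_u-d^c\varphi|^2\quad\text{in }U.
\]
\end{definition}

The two formulas agree where $d\varphi=0$. We have $e(u)\geq0$ and
\begin{equation}\label{compare}
|du|^2\leq2e(u)+2|d\varphi|^2.
\end{equation}
In case (I), $e(v)$ is bounded by Lemma \ref{proto}. Thus $\E(v)<\infty$ in both cases. Since the metric is K\"ahler, $d^c\varphi$ is co-closed. Consequently, if $u=v$ outside a compact set, then $\int\langle d(t_u-t_v),d^c\varphi\rangle=0$ and
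\begin{equation}\label{null}
\E(u)-\E(v)=\int_M\big(|du|^2-|dv|^2\big).
\end{equation}

\begin{lemma}[Property (i)]\label{limit}
There is a harmonic section $u$ with $\E(u)<\infty$. It satisfies (i) of Theorem \ref{exist}.
\end{lemma}

\begin{proof}
The second assertion follows from the first by \eqref{fermi} and \eqref{compare}. For compact $M$ the first is known (\cite{KS2}, \cite{DP}). Otherwise, exhaust $M$ by smooth relatively compact domains $\Omega_j$. Let $u_j$ solve the Dirichlet problem on $\Omega_j$ with boundary values $v$, and extend it by $v$. By \eqref{null}, $u_j$ minimizes $\E$ among sections equal to $v$ outside $\Omega_j$. Hence $\E(u_j)$ is nonincreasing, and it converges.

By \eqref{compare}, the $u_j$ have bounded energy on each compact set. So, for large $j$, they are uniformly Lipschitz on each compact subset of $\tilde M$. Fix $x_0\in\tilde M$ and $\beta_1,\beta_2\in\pi_1(M)$ whose images are loxodromic without a common fixed point. By \eqref{proper}, $u_j(x_0)$ is bounded. Thus all derivatives of $u_j$ are locally uniformly bounded.

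For $i<j$, let $\delta=\dist(u_i,u_j)$ and let $\bar u$ be the midpoint of $u_i$ and $u_j$. Denote by $\perp$ the component normal to the geodesic joining them. The tangential part of $d\bar u$ is the average of those of $du_i$ and $du_j$. Its normal part is $(du_i^\perp+du_j^\perp)/(2\cosh\frac\delta2)$. Therefore, almost everywhere,
\[
|du_i|^2+|du_j|^2-2|d\bar u|^2\geq\tfrac12|d\delta|^2+\tanh^2\tfrac\delta2\,\big(|du_i^\perp|^2+|du_j^\perp|^2\big).
\]
Since $\E(\bar u)\geq\E(u_j)$, integration and \eqref{null} give
\begin{equation}\label{convex}
\int_M\tfrac12|d\delta|^2+\tanh^2\tfrac\delta2\,\big(|du_i^\perp|^2+|du_j^\perp|^2\big)\leq\E(u_i)-\E(u_j)\longrightarrow0
\end{equation}
as $i,j\to\infty$.

We claim that $\delta\to0$ locally uniformly. If not, there are a sequence of pairs $(i,j)$ and a bounded smooth domain $\Omega\subset\tilde M$, containing $x_0,\beta_1x_0,\beta_2x_0$, with $\sup_\Omega\delta\geq2c>0$. Uniformly Lipschitz maps whose gradients tend to zero in $L^2(\Omega)$ have oscillation tending to zero. So \eqref{convex} gives $\delta\geq c$ on $\Omega$ eventually, and then $du_i^\perp,du_j^\perp\to0$ in $L^2(\Omega)$.

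Let $\xi(x)\in\partial\HH$ be the endpoint of the ray from $u_i(x)$ through $u_j(x)$. It is represented by the null vector $\nu=u_j-e^{-\delta}u_i$, and
\[
d\nu\equiv du_j^\perp-e^{-\delta}du_i^\perp\pmod\nu.
\]
Hence $|d\xi|\leq C(|du_i^\perp|+|du_j^\perp|)$ on $\Omega$, and the oscillation of $\xi$ tends to zero. But $\xi(\beta_kx_0)=\rho(\beta_k)\xi(x_0)$, which contradicts \eqref{nofix}.

Thus $u_j$ converges locally uniformly, and hence smoothly, to a harmonic section $u$. Fatou's lemma gives $\E(u)\leq\E(v)$.
\end{proof}

\begin{lemma}[Property (ii)]\label{bochner}
The section $u$ satisfies $dd^cu=Tu$ and $T\wedge T=0$.
\end{lemma}

\begin{proof}
Write $dd^cu=B+Tu$. Then $B$ is a real $(1,1)$-form with values in the tangent space of $\HH$, and it is primitive by \eqref{harm}. We have $d^cT=-\langle B\wedge d^cu\rangle$ and
\[
dd^cT=-\langle dd^cu\wedge dd^cu\rangle=-\langle B\wedge B\rangle+T\wedge T.
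\]
The Hodge--Riemann relations give Sampson's formula \cite{Sa}:
\begin{equation}\label{sampson}
Q:=dd^cT\wedge\omega^{n-2}=c_n|B|^2\omega^n+T\wedge T\wedge\omega^{n-2},\qquad c_n>0.
\end{equation}
Both terms are nonnegative, and the second vanishes only where $T$ has rank at most one. It suffices to prove $Q=0$.

In case (II), $u$ has finite energy. For a compactly supported $\chi$, integration by parts gives
\[
\int\chi^2Q\leq C\sup|d\chi|\,\Big(\int\chi^2Q\Big)^{1/2}\Big(\int|du|^2\Big)^{1/2}.
\]
Since $M$ is complete, $Q=0$.

In case (I), let $\chi_R=\chi(\sigma-R)$, where $\chi$ decreases from $1$ on $(-\infty,0]$ to $0$ on $[1,\infty)$. Put $\Xi=dd^c\chi_R\wedge\omega^{n-2}$. The forms $d\chi_R$ and $\Xi$ are uniformly bounded, and their supports leave every compact set. We have $\int\chi_RQ=\int T\wedge\Xi$.

In $U$, let $\alpha=dt_u-d^c\varphi$ and
\[
T_0=(T-dt_u\wedge d^ct_u)+\alpha\wedge J\alpha.
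\]
Outside $U$, let $T_0=T$. The form $T_0$ is nonnegative with trace $e(u)\in L^1$, so $\int T_0\wedge\Xi\to0$ as $R\to\infty$. Next,
\[
T-T_0=d\varphi\wedge\alpha+Jd\varphi\wedge J\alpha+d\varphi\wedge d^c\varphi.
\]
As $\Xi$ has type $(n-1,n-1)$, it follows that
\[
(T-T_0)\wedge\Xi=(2\,d\varphi\wedge dt_u-d\varphi\wedge d^c\varphi)\wedge\Xi.
\]
The first term is $2d(\varphi\,dt_u\wedge\Xi)$ and has integral zero. Put $\Theta=dd^c\varphi$ and $\alpha_v=dt_v-d^c\varphi$. Then $\Theta=-d\alpha_v$ and $dd^c(d\varphi\wedge d^c\varphi)=-\Theta\wedge\Theta$. Therefore
\[
\int(T-T_0)\wedge\Xi=\int\chi_R\,\Theta\wedge\Theta\wedge\omega^{n-2}=\int d\chi_R\wedge\alpha_v\wedge\Theta\wedge\omega^{n-2}.
\]
By Lemma \ref{proto}, $\alpha_v\wedge\Theta$ extends smoothly to $\bar X$. Since $X$ has finite volume, the last integral tends to zero. Monotone convergence gives $Q=0$.
\end{proof}

\begin{lemma}[Property (iii)]\label{analytic}
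The section $u$ is real analytic, and $Z$ is a proper complex analytic subset of $M$.
\end{lemma}

\begin{proof}
In holomorphic coordinates, Lemma \ref{bochner} says that
\begin{equation}\label{pluri}
u_{j\bar k}=\langle u_j,u_{\bar k}\rangle\,u.
\end{equation}
In particular, \eqref{harm} holds for the Euclidean metric. Analyticity follows by the usual parameter argument. Fix $s>n+2$. On a small ball about $0$, the linearization of \eqref{harm} is an isomorphism $H^s\cap H^1_0\to H^{s-2}$ of Sobolev spaces of $V$-valued functions. Let $\chi$ be a cutoff function with $\chi(0)=1$, and let $\Phi_a(x)=x+\chi(x)a$. The map $u\circ\Phi_a$ has the same boundary values as $u$ and depends continuously on $a$. It solves \eqref{harm} for the pullback metric, which depends analytically on $a$. By the analytic implicit function theorem, $a\mapsto u\circ\Phi_a(0)=u(a)$ is analytic.

Now write $u(x)=\hat u(x,\bar x)$, with $\hat u(x,y)$ holomorphic on a polydisk. For fixed $x$, the complexification of \eqref{pluri} is a homogeneous linear system of differential equations in $y$ for $\partial_{x_j}\hat u(x,y)$. Hence $du(x)=0$ if and only if $\partial_{x_j}\hat u(x,0)=0$ for all $j$. This defines a complex analytic set. It is proper because $\rho$ has no fixed point.
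\end{proof}

\section{Factorization of pluriharmonic maps}\label{sec:leaves}

We keep the hypotheses of \S\ref{sec:exist}, and regard $\pi_1(M)$ as a subgroup of $\pi_1(X)$.

\begin{theorem}[Dichotomy]\label{dichotomy}
One of the following holds:
\begin{itemize}
\item[(a)] There are uncountably many irreducible closed algebraic hypersurfaces $Y\subset X$ such that, for a suitable base path, a finite index subgroup of $\pi_1(Y^\nu)$ maps into $\ker\rho$.
\item[(b)] $\rho=\Psi\circ\vartheta$ as in Theorem \ref{hyperbolic}(ii), and the image of $\rho$ contains loxodromic elements of arbitrarily small translation length.
\end{itemize}
\end{theorem}

\begin{proof}
Apply Lemma \ref{infinite} or Lemma \ref{finite} below, according to whether the set $\mathcal S$ of Definition \ref{returns} is infinite or finite.
\end{proof}

Let $u$ be given by Theorem \ref{exist}, and let $M^\circ=M\setminus Z$. Its preimage $\tilde M^\circ\subset\tilde M$ is connected. Since $T\wedge T=0$, the vectors $u_j$ are proportional. Where $u_1\neq0$, write $u_j=a_ju_1$. Differentiating and using \eqref{pluri} gives $\bar\partial a_j=0$. Thus $\ker\partial u$ is a holomorphic hyperplane field on $M^\circ$. It is involutive because it consists of the $(1,0)$-vectors that annihilate $u$.

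We obtain a holomorphic foliation of $M^\circ$. On a flow box in $\tilde M^\circ$,
\[
u=w\circ z,
\]
where $z$ is a holomorphic submersion onto a disk $\Delta$ and $w:\Delta\to\HH$ is an analytic harmonic map. Moreover $T=z^*\mu$, where $\mu=\langle dw\wedge d^cw\rangle$ is the area form of an analytic conformal metric $h$ on $\Delta$. The metric $h$ is invariant under holonomy.

If $w$ maps a set of positive measure into a closed linear subspace of $V$, then by analyticity that subspace contains $u(\tilde M)$. The closed span of $u(\tilde M)$ is $\rho$-invariant, so minimality gives:
\begin{equation}\label{span}
\text{the image under $w$ of a set of positive measure spans $V$ densely.}
\end{equation}
A harmonic map of rank one has image in a geodesic. By \eqref{span}, $w$ therefore has rank two on a dense open set.

We next describe the infinitesimal symmetries of $w$. Put $k(a,b)=\langle w(a),w(b)\rangle$. Let $\mathfrak g$ be the Lie algebra of holomorphic vector fields $\xi$ on $\Delta$, viewed as real vector fields, such that
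\begin{equation}\label{killing}
(\xi_a+\xi_b)\,k(a,b)=0.
\end{equation}
Their flows preserve $k$, and hence $h$. So $\dim\mathfrak g\leq3$. On a simply connected analytic Riemannian manifold, every germ of a Killing field extends globally \cite{No}, and \eqref{killing} persists under this extension. Thus $\mathfrak g$ is unchanged when $\Delta$ is replaced by a smaller disk.

\begin{lemma}\label{symmetry}
If $\mathfrak g\neq0$, then $\rho=\Psi\circ\vartheta$, where $\mathsf G$ is $\PSL_2(\R)$ or $\PGL_2(\R)$, $\Psi:\mathsf G\to\Isom(\HH)$ is continuous and injective, and the image of $\vartheta$ together with $\PSL_2(\R)$ generates $\mathsf G$. Moreover, the action $\Psi$ is metrically proper and multiplies the translation lengths of hyperbolic elements by a constant $c>0$.
\end{lemma}

\begin{proof}
The simply connected group $\tilde S$ with Lie algebra $\mathfrak g$ acts locally on $\Delta$ and preserves $k$. By \eqref{span}, each $s$ near the identity determines a unique isometry $\Psi(s)$ with $\Psi(s)\circ w=w\circ s$. This local homomorphism extends to a continuous homomorphism $\Psi:\tilde S\to\Isom(\HH)$. Its image $S$ is nontrivial, since $w$ has rank two somewhere.

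The group $S$ does not change when the flow box is shrunk. Since $\tilde M^\circ$ is connected, it is the same for all flow boxes. Hence it is normalized by the image of $\rho$. Let $G^+$ be the group generated by $S$ and the image of $\rho$. By Lemma \ref{normal}, $S$ is non-elementary. So $\tilde S$ is neither solvable nor compact, and $\mathfrak g=\mathfrak{sl}_2(\R)$.

The centralizer of $S$ in $G^+$ is normal and fixes the endpoints of a loxodromic element of $S$. By Lemma \ref{normal} it is trivial. Therefore $S\simeq\PSL_2(\R)$, and conjugation embeds $G^+$ in $\Aut(\PSL_2(\R))=\PGL_2(\R)$. This gives $\mathsf G$, $\vartheta$ and $\Psi$.

Some $g\in\PSL_2(\R)$ has loxodromic image. It is not elliptic, since compact groups have bounded orbits. It is not parabolic, since a parabolic element is conjugate to its square. So the diagonal one-parameter group has positive linear drift in $\HH$. This gives the assertion on translation lengths. Properness follows from the Cartan decomposition and the fact that $\Psi(\mathsf{SO}(2))$ fixes a point.
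\end{proof}

Fix a flow box which embeds in $M^\circ$ and for which $w$ is an embedding, and identify $\Delta$ with a transversal. Write $\Delta(a,r)$ for the balls of $h$. Fix $a_0\in\Delta$ and $\epsilon>0$ so small that $\Delta(a_0,10\epsilon)$ is convex and relatively compact, and the injectivity radius at its points exceeds $10\epsilon$.

\begin{definition}\label{returns}
Let $\mathcal S$ be the set of holomorphic embeddings $\psi:\Delta(a_0,2\epsilon)\to\Delta$ such that $\psi(a_0)\in\Delta(a_0,2\epsilon)$ and $w\circ\psi=g\circ w$ for some $g$ in the image of $\rho$.
\end{definition}

The elements of $\mathcal S$ are isometries of $h$. Suppose $a,b\in\Delta_0:=\Delta(a_0,\epsilon)$ lie on the same leaf of $M^\circ$. The holonomy from $a$ to $b$ is a germ $\psi$ with $w\circ\psi=g\circ w$ for some $g$ in the image of $\rho$. Since $h$ is analytic, $\exp_b\circ\,d\psi\circ\exp_a^{-1}$ extends it to an isometry on $\Delta(a,3\epsilon)$. The relation persists by analyticity, so $\psi\in\mathcal S$. Consequently,
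\begin{equation}\label{count}
\text{every leaf meets $\Delta_0$ in at most $|\mathcal S|$ points.}
\end{equation}

\begin{lemma}\label{infinite}
If $\mathcal S$ is infinite, then (b) holds.
\end{lemma}

\begin{proof}
Choose a uniformly convergent sequence of distinct elements of $\mathcal S$, and compose each with the inverse of the next. We get holomorphic isometries $\psi_j\neq\mathrm{id}$ on $\Delta_0$ with $\psi_j\to\mathrm{id}$ and $w\circ\psi_j=g_j\circ w$, where $g_j$ is in the image of $\rho$. Since $w$ is injective, $g_j\neq1$.

Let $\epsilon_j=|\psi_j(a_0)-a_0|+|\psi_j'(a_0)-1|$. An isometry is determined by its one-jet through the exponential map, so $\epsilon_j>0$ and $\sup|\psi_j-\mathrm{id}|\leq C\epsilon_j$. By Montel's theorem, a subsequence of $(\psi_j-\mathrm{id})/\epsilon_j$ converges to a holomorphic vector field with nonzero one-jet at $a_0$. It satisfies \eqref{killing}, because $\psi_j$ preserves $k$. Thus Lemma \ref{symmetry} applies.

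Suppose that $\vartheta$ had discrete image. Since $\Psi$ is proper and $g_jw(a_0)\to w(a_0)$, a subsequence of the $g_j$ would be constant. Its value would fix $w(\Delta_0)$ pointwise, so it would be the identity by \eqref{span}. This is a contradiction. The image of $\vartheta$ is thus neither discrete nor virtually solvable, and so it is dense in $\mathsf G$. It contains hyperbolic elements of arbitrarily small translation length, and (b) follows.
\end{proof}

\begin{lemma}\label{finite}
If $\mathcal S$ is finite, then (a) holds.
\end{lemma}

\begin{proof}
Let $L_a\subset M^\circ$ be the leaf through $a\in\Delta_0$. In a flow box, $|du|^2d\mathrm{vol}=T\wedge\omega^{n-1}/(n-1)!$ is the product of $\mu$ with the volume of the plaques. Since holonomy preserves $\mu$, \eqref{count} gives, for every Borel set $W\subset M$,
\begin{equation}\label{coarea}
\int_{\Delta_0}\mathrm{vol}(L_a\cap W)\,d\mu(a)\leq|\mathcal S|\int_W|du|^2.
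\end{equation}
By \eqref{coarea}, Theorem \ref{exist}(i) and \eqref{span}, almost every $a$ has the following properties:
\begin{itemize}
\item $L=L_a$ has finite volume outside every neighborhood of $\Dl$, and in every set $\{r_u\geq\delta\}$;
\item $w(a)$ lies on none of the countably many axes of loxodromic meridians;
\item the stabilizer of $w(a)$ in $\pi_1(M)$ is $\ker\rho$.
\end{itemize}
Fix such a point. The leaf $L$ has locally finitely many plaques, so it is a closed submanifold of $M^\circ$. We will use Bishop's theorem \cite{Bi}: a pure dimensional analytic set in the complement of an analytic subset has analytic closure if its volume is locally finite near that subset. It shows that the closure $\bar L$ in $M$ is analytic.

We claim that $L$ has finite volume. Only case (I) needs an argument. Here the closure of $L$ in $\bar X\setminus\Dl$ is also analytic. The function $r_u$ is positive and locally constant on $L\cap U$. Take a neighborhood $U'\Subset U$ of $\Dl$. Only finitely many irreducible components of the closure of $L$ in $U\setminus\Dl$ meet the compact set $\partial U'$. Each of them meets $L$ in a connected set, so $r_u$ takes finitely many values on $L\cap\partial U'$. Unless $L\subset U'$, in which case $r_u$ is constant on $L$, each point of $L\cap U'$ can be joined to $\partial U'$ within $L\cap\overline{U'}$. Hence $r_u\geq\delta>0$ on $L\cap U'$, which proves the claim.

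Take a small ball in $X$ and a smaller concentric one. By Lelong's lower bound for the volume of an analytic set, $\bar L$ meets only finitely many sheets of $M$ over the smaller ball. Thus $\pi:\bar L\to X$ is finite and proper, and its image $Y$ is an irreducible analytic hypersurface of finite volume. By the theorems of Bishop and Chow, $Y$ is algebraic.

The image of $\pi_1(L)$ in $\pi_1(M)$ fixes $w(a)$, so it lies in $\ker\rho$. The map $\pi_1(L)\to\pi_1(\bar L^\nu)$ is onto. The image of $\pi_1(\bar L^\nu)$ in $\pi_1(Y^\nu)$ has finite index, because $\bar L^\nu\to Y^\nu$ is finite and surjective. So $Y$ has the required property. Finally, each $\pi^{-1}(Y)$ has countably many irreducible components. By \eqref{count}, uncountably many hypersurfaces $Y$ arise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyperbolic}]
Apply Theorem \ref{dichotomy} with $M=X$. In case (a), Lemma \ref{shaf} gives a fibration with $\rho(F_f)$ finite. This normal subgroup is trivial by Lemma \ref{normal}.
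\end{proof}

The same proof gives the following form, which is the one we use below.

\begin{corollary}\label{gap}
Let $\pi_1(X)$ act non-elementarily on $\HH$, and assume that the positive translation lengths are bounded away from zero. Then there is a fibration $f:X\to C$ such that $F_f$ fixes the minimal subspace pointwise. In particular, if $\pi_1(X)$ acts non-elementarily on a simplicial tree, some $F_f$ fixes an edge and infinitely many ends.
\end{corollary}

\section{Representations in the Cremona group}\label{sec:cremona}

The Jonqui\`eres group $\mathcal J=\PGL_2(\C(x))\rtimes\PGL_2(\C)$ consists of the maps
\[
g:(x,y)\mapsto\big(\bar g(x),\,M_g(x)\cdot y\big).
\]
We use the following facts about $\Bir$ and its action on the Picard--Manin space.
\begin{itemize}
\item[(C1)] A subgroup is bounded if and only if it fixes a point. It is then conjugate to a subgroup of $\Aut(S)$, for a smooth projective rational surface $S$, with a finite index subgroup in $\Aut^0(S)$ \cite{Ca}, \cite{Ur}.
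\item[(C2)] The translation lengths of loxodromic elements are bounded below by a positive constant \cite[Corollary 2.7]{BC}.
\item[(C3)] A subgroup with a loxodromic element and an infinite bounded normal subgroup is conjugate into $(\C^*)^2\rtimes\mathsf{GL}_2(\Z)$ (Cantat's appendix to \cite{DP}).
\item[(C4)] A finitely generated elementary subgroup is bounded, virtually solvable, or conjugate into $\mathcal J$ (\cite{Ca}, \cite{Ur}; see also \cite[Theorem 4.3.1]{Z1}).
\item[(C5)] An element that is distorted in a finitely generated subgroup generates a bounded group \cite{BF}, \cite{CC}.
\end{itemize}

For $q\in\PP^1$, let $\TT_q$ be the Bruhat--Tits tree of $\PGL_2(\C(x))$ for the valuation at $q$, with standard vertex $o_q$. An element $g\in\mathcal J$ maps $\TT_q$ isomorphically onto $\TT_{\bar gq}$ (cf.~\cite{LPU}). Put
\[
|g|=\sum_qd_{\TT_{\bar gq}}(go_q,o_{\bar gq}),\qquad\text{so that}\quad|gg'|\leq|g|+|g'|.
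\]
If the entries of $M_g$ are coprime binary forms of degree $k$, the term at $q$ is the order of vanishing of $\det M_g$ at $q$. Hence $|g|=2k$, and a subgroup of $\mathcal J$ is bounded if and only if $|\cdot|$ is bounded on it. For an element of $\PGL_2$ over any field, we write $\tau=\tr^2/\det$. In the tree of a discrete valuation, the element is hyperbolic if $\tau$ has negative valuation.

In the next three lemmas, $\rho:\pi_1(X)\to\mathcal J$ satisfies (B) and has unbounded image $G$. Let
\[
K=G\cap\PGL_2(\C(x)),\qquad A=G/K\subset\PGL_2(\C).
\]
By (B), $K$ is either finite or not virtually solvable. In the second case it is Zariski dense in $\PGL_2$.

\begin{lemma}\label{traces}
If $K$ is infinite, then $\tau(k)\in\C(x)$ is nonconstant for some $k\in K$.
\end{lemma}

\begin{proof}
Assume otherwise, and let $\tilde K$ be the preimage of $[K,K]$ in $\mathsf{SL}_2(\C(x))$. Its traces lie in $\C$. By Burnside's theorem, it contains a basis $k_1,\dots,k_4$ of the matrix algebra $\mathsf M_2(\C(x))$. The map $b\mapsto(\tr bk_i)_i$ embeds the $\C$-span of $\tilde K$ in $\C^4$. This span is therefore a $\C$-form of $\mathsf M_2(\C(x))$. By the Skolem--Noether theorem, we may conjugate $G$ so that it equals $\mathsf M_2(\C)$.

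For $g\in G$, the automorphism $b\mapsto(M_gbM_g^{-1})\circ\bar g^{-1}$ preserves $\tilde K$. So $M_g$ normalizes $\mathsf M_2(\C)$, and $M_g\in\PGL_2(\C)$. Hence $G$ is bounded, a contradiction.
\end{proof}

\begin{lemma}\label{Kinfinite}
If $K$ is infinite, there is a fibration $f:X\to C$ with $\rho(F_f)$ finite.
\end{lemma}

\begin{proof}
By Lemma \ref{traces}, some $\tau(k)$ is nonconstant and has a pole $p$. Then $k$ is hyperbolic on $\TT_p$. Since $K$ is Zariski dense, it acts non-elementarily on $\TT_p$. Let $G_p\supset K$ be the stabilizer of $p$, and let $M\to X$ be the covering with $\pi_1(M)=\rho^{-1}(G_p)$. Write $\HH_q=\HH_{\TT_q}$, and let $\HH\subset\HH_p$ be the minimal subspace for $G_p$.

We first verify hypothesis (II). The group $G$ acts isometrically on the complete CAT(0) space
\[
\mathcal X=\Big\{(x_q)\in\prod_q\HH_q:\ \sum_q\dist(x_q,o_q)^2<\infty\Big\},
\]
and $g$ moves $(o_q)$ by at most $2|g|$. Cover $\bar X$ by finitely many polydisks $P$, as in Lemma \ref{proto}. The monodromy group of $P\setminus D$ is generated by finitely many commuting elements, each of which generates a bounded group. So it is bounded and fixes a point of $\mathcal X$. This point defines a flat section $(x^P_q)$ over $P\setminus D$.

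Take the mean of these sections in each coordinate, with weights a smooth partition of unity on $\bar X$. Near each point of $\bar X$, the sums $\sum_q\dist(x^P_q,x^{P'}_q)^2$ are finite and constant. By \eqref{mean}, we obtain an equivariant family of smooth maps $v_q:\tilde X\to\HH_q$ with $\sum_q|dv_q|^2$ bounded. The map $v_p$ is a section over $M$, and
\[
\int_M|dv_p|^2=\int_X\sum_{q\in A\cdot p}|dv_q|^2<\infty.
\]
Composing $v_p$ with the nearest point projection to $\HH$ gives (II).

Translation lengths on $\HH$ are integers, so (a) of Theorem \ref{dichotomy} holds. Let $N$ be the kernel of the action of $G_p$ on $\HH$. It fixes infinitely many ends of $\TT_p$, and hence $N\cap K=1$. As $N$ and $K$ are normal in $G_p$, they commute. For $g\in N$ we get
\[
\tau(k)=\tau(gkg^{-1})=\tau(k)\circ\bar g^{-1}.
\]
Only finitely many M\"obius transformations preserve a nonconstant rational function, so $N$ is finite. Thus $\pi_1(Y^\nu)$ has finite image in $G$ for the hypersurfaces of (a), and Lemma \ref{shaf} applies.
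\end{proof}

\begin{lemma}\label{Kfinite}
If $K$ is finite, there is a fibration $f:X\to C$ with $\rho(F_f)$ finite.
\end{lemma}

\begin{proof}
By (B), $A$ is Zariski dense in $\PGL_2(\C)$. It lies in $\PGL_2(\mathbb K)$ for a finitely generated field $\mathbb K$. Suppose first that some $\tau(a)$, $a\in A$, is not an algebraic integer. Then $\tau(a)$ has negative valuation for some discrete valuation of $\mathbb K$ (cf.~\cite{Ba}), and $A$ acts non-elementarily on the corresponding tree. By Corollary \ref{gap}, some $F_f$ fixes three ends. So it maps trivially to $A$, and $\rho(F_f)\subset K$.

Now suppose that all $\tau(a)$ are algebraic integers. The traces $\tau(a)-1$ of the adjoint representation lie in the ring of integers $R$ of a number field. The group $\mathrm{Ad}(A)$ contains a basis $a_1,\dots,a_9$ of $\mathsf M_3(\C)$, and $b\mapsto(\tr ba_i)_i$ embeds its $\Z$-span in $R^9$. Left multiplication on this span embeds $A$ in some $\mathsf{GL}_N(\Z)$. By Mal'cev's theorem, the solvable subgroups of $A$ are polycyclic. Hence every stabilizer $G_q$, $q\in\PP^1$, is virtually polycyclic.

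The group $G$ acts on the set of oriented edges of all the trees $\TT_q$. Let $\mathcal A$ be the set of edges that point towards the vertices $o_q$. The symmetric difference of $\mathcal A$ and $g\mathcal A$ has $2|g|$ elements, a number which is finite but unbounded. Since $G$ is finitely generated, all these differences lie in finitely many orbits. In one orbit $G/G_e$ their sizes are unbounded, so $\mathcal A$ and its complement both meet this orbit in infinite sets. Thus the Schreier graph of $G/G_e$ has more than one end. The subgroup $G_e$ lies in some $G_q$, so it is virtually polycyclic.

For a finitely generated group $G$ with such a subgroup, the algebraic torus theorem of Dunwoody and Swenson \cite{DS} gives three possibilities.
\begin{itemize}
\item \emph{$G$ is virtually polycyclic.} This is excluded by (B).
\item \emph{$G$ has a non-elementary Fuchsian quotient with virtually polycyclic kernel.} Translation lengths in a finitely generated Fuchsian group are bounded away from zero. By Corollary \ref{gap}, some $\rho(F_f)$ lies in the kernel.
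\item \emph{$G$ splits over a virtually polycyclic subgroup.} If $G$ fixed an end of the Bass--Serre tree or preserved a line, it would be amenable. But $A$ contains a nonabelian free group. So the action is non-elementary, and by Corollary \ref{gap} some $\rho(F_f)$ fixes an edge.
\end{itemize}
In the last two cases $\rho(F_f)$ is a virtually polycyclic normal subgroup of $G$. It is finite by (B).
\end{proof}

\begin{proof}[Proof of Theorem \ref{cremona}]
We consider the two types of action on the Picard--Manin space.
\begin{itemize}
\item {\bf $G$ is non-elementary.} By (C2) and Corollary \ref{gap}, there is a fibration such that $\rho(F_f)$ fixes a point. So $\rho(F_f)$ is bounded. If it is infinite, (C3) conjugates $G$ into $(\C^*)^2\rtimes\mathsf{GL}_2(\Z)$, which contradicts (A). It also contradicts (B), because bounded subgroups of this group have finite image in $\mathsf{GL}_2(\Z)$ and are therefore virtually abelian.
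\item {\bf $G$ is elementary.} Then (B) holds, and by (C4) we may assume $G\subset\mathcal J$. The conclusion follows from Lemmas \ref{Kinfinite} and \ref{Kfinite}.\qedhere
\end{itemize}
\end{proof}

\section{Rigidity of complex hyperbolic lattices}\label{sec:lattices}

\begin{proof}[Proof of Theorem \ref{lattices}]
Choose a torsion-free subgroup $\Gamma_0\subset\Gamma$ of finite index whose parabolic elements have no rotational part \cite{Hu}. Then $\rho$ is injective on $\Gamma_0$. The quotient $X$ of the ball by $\Gamma_0$ is projective or has a smooth projective toroidal compactification \cite{Mok}. Each meridian is central in a cusp group, which is a lattice in the Heisenberg group of dimension $2m-1$. Meridians are therefore distorted, and by (C5) their images generate bounded groups. By the Borel density theorem, $\Gamma_0$ has no nontrivial virtually solvable normal subgroup. Thus (B) holds.

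If $\rho(\Gamma_0)$ were unbounded, Theorem \ref{cremona} would give a fibration with $F_f$ finite, and hence trivial. A general fiber would then lift to the ball. This is impossible, since the fiber has positive dimension and bounded holomorphic functions on a connected quasi-projective manifold are constant. So $\rho(\Gamma_0)$ is bounded, and so is $\rho(\Gamma)$.

By (C1), we may assume $\rho(\Gamma)\subset\Aut(S)$ and $\rho(\Gamma_1)\subset\Aut^0(S)$, where $\Gamma_1\subset\Gamma_0$ has finite index. If $S=\PP^2$, then $\rho(\Gamma)\subset\PGL_3(\C)$. Otherwise $S$ has a birational morphism onto a Hirzebruch surface $\mathbb F_e$, and the connected group $\Aut^0(S)$ descends to a subgroup of $\Aut^0(\mathbb F_e)$. The latter is $\PGL_2(\C)^2$ if $e=0$, and maps to $\PGL_2(\C)$ with solvable kernel if $e>0$. By Borel density, $\Gamma_1$ has no nontrivial solvable normal subgroup and no two commuting nontrivial normal subgroups. Hence $\Gamma_1$ embeds in $\PGL_2(\C)$. This proves (ii).

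Finally, assume that $\Gamma$ is not uniform, and let $N\subset\Gamma_1$ be a cusp group. It is nilpotent and not virtually abelian, so it does not embed in $\PGL_2(\C)$. Therefore $S=\PP^2$. After passing to a finite index subgroup of $N$, the Zariski closure of $\rho(N)$ is a connected nonabelian nilpotent subgroup of $\PGL_3(\C)$. It is thus conjugate to the group of unipotent upper triangular matrices, and $\rho$ maps the infinite cyclic center of $N$ injectively into the center $\C$ of this group.

The commutator pairing on $N$ modulo its center is a nondegenerate alternating form on $\Z^{2m-2}$. Up to a nonzero constant, it is the pullback of the determinant form on $\C^2$ by a homomorphism $\Z^{2m-2}\to\C^2$. Its rank is therefore at most two. Hence $m=2$, which proves (i).
\end{proof}

\end{document}
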